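\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\sat}{\mathrm{sat}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Polar actions on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C35; Secondary 57S20}

\begin{abstract}
We classify the polar actions on Riemannian symmetric spaces of noncompact type, with no restriction on the rank, the cohomogeneity or the section. They are built by canonical extension from trivial actions, Hermann actions, seven exceptional actions related to $G_2$, and polar actions on hyperbolic spaces. The latter are reductive or determined by a polar representation with an abelian section. We also give a criterion for orbit equivalence.
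\end{abstract}

\keywords{Polar actions, hyperpolar actions, cohomogeneity one actions, symmetric spaces, parabolic subgroups}

\maketitle

\section{Introduction}

A proper isometric action on a Riemannian manifold is polar if some complete connected submanifold, called a section, meets all orbits and is perpendicular to them. It is hyperpolar if the section is flat. Cohomogeneity one actions on symmetric spaces are the simplest examples, the sections being normal geodesics. The basic problem is to find all polar actions on a given space up to orbit equivalence, that is, up to isometries that map orbits to orbits.

On irreducible compact symmetric spaces the answer is known. In rank at least two, nontrivial polar actions are hyperpolar, by Kollross and Lytchak~\cite{KL}. Those of cohomogeneity at least two have the orbits of a Hermann action, by Kollross~\cite{Ko02}. Duality transfers these results to the noncompact spaces, but only for reductive algebraic groups~\cite{Ko11}.

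For arbitrary groups on spaces of noncompact type, most work has concerned cohomogeneity one. Berndt and Tamaru~\cite{BT13} reduced this case to two constructions involving parabolic subgroups, the canonical extension and the nilpotent construction. Berndt and Dom\'inguez-V\'azquez~\cite{BD} then obtained the classification on $G_2^\C/G_2$, $SL_3(\C)/SU_3$ and $SO^0_{2,n+2}/SO_2SO_{n+2}$. After further progress in~\cite{DDR,DDO}, Sanmart\'in-L\'opez and Solonenko~\cite{SS} completed the list for all spaces of noncompact type. They left open which actions in the list are equivalent to each other.

Much less was known in higher cohomogeneity. All polar actions had been determined only on real and complex hyperbolic spaces~\cite{Wu,DDK}; see the introduction of~\cite{DL26}. Among the actions without singular orbits, there are classifications of the hyperpolar ones~\cite{BDT}, of the polar ones of cohomogeneity two on irreducible spaces~\cite{DL23}, and of the polar ones in rank one~\cite{DL26}.

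In this article we classify the polar actions on every symmetric space of noncompact type (Theorem~\ref{th:main}). Each of them is assembled from independent actions on the factors of a boundary component, which we call blocks, and from a group of translations. In Theorem~\ref{th:congruence} we show that these ingredients are unique up to the action of a finite group, which reduces the congruence problem to the conjugacy classes of the blocks. As special cases we obtain all hyperpolar actions (Corollary~\ref{cor:hyperpolar}) and all polar homogeneous foliations (Corollary~\ref{cor:foliations}). We do not use the classifications in~\cite{BT13,BD,SS}. The results on reductive groups that we do use are collected in Theorem~\ref{th:known}.

The nonreductive blocks of rank one are described by polar representations with an abelian section, as in the classification on complex hyperbolic spaces~\cite{DDK}. For quaternionic hyperbolic spaces we do not enumerate these representations. In the hyperpolar case they are enumerated in~\cite{DDR}.

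The canonical extension is due to Berndt and Tamaru; for its use with polar actions see~\cite{BDT,DV}. Our main tool is the standard fact that vectors in orthogonal submodules of a polar slice representation lie in a common section. It forces the nilpotent part of the acting algebra to be an ideal of an Iwasawa nilpotent subalgebra, compatible with the root space decomposition. In cohomogeneity one, such a compatibility was obtained in~\cite{SS} by a different method, based on transitive actions.

Section~\ref{sec:prelim} fixes the notation and states the two main theorems. In Section~\ref{sec:reduction} we split a polar action into pieces, and in Section~\ref{sec:irreducible} we identify the pieces. Section~\ref{sec:congruence} deals with orbit equivalence, and Section~\ref{sec:special} with some special cases.

\section{Parabolic subgroups and polar actions}\label{sec:prelim}

\subsection{Parabolic subgroups}
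We refer to~\cite{Kn} and~\cite{BT13} for this material. Let $M=G/K$ be a symmetric space of noncompact type, with $G=I^0(M)$ and $K$ the stabilizer of a point $o$. Let $\g g=\g k\oplus\g p$ be the Cartan decomposition and $\theta$ the Cartan involution. The metric comes from an invariant form $\B$ which on each simple ideal is a positive multiple of the Killing form. Unless $\B$ is mentioned, orthogonality and the symbol $\ominus$ refer to the inner product $\langle X,Y\rangle=-\B(X,\theta Y)$. The adjoint of $\ad X$ is $-\ad\theta X$. We write $\hat X=X-\theta X$, and similarly for subspaces. Then
\begin{equation}\label{eq:bracket}
[\hat X,\hat Y]=(1+\theta)\bigl([X,Y]-[\theta X,Y]\bigr).
\end{equation}

Fix a maximal abelian subspace $\g a\subset\g p$, with restricted roots $\Sigma$, root spaces $\g g_\beta$ of dimension $m_\beta$, and $\g g_0=\g k_0\oplus\g a$. Let $H_\beta\in\g a$ be dual to $\beta$. Choose simple roots $\Lambda$, and let $\g n$ be the sum of the positive root spaces. For $X,Y\in\g g_\beta$ we have $[\theta X,X]=|X|^2H_\beta$, and $[\theta X,Y]\in\g k_0$ if $X\perp Y$. With the Jacobi identity this gives
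\begin{equation}\label{eq:jacobi}
[\hat X,[\hat X,\hat Y]]=2|\beta|^2|X|^2\hat Y\qquad\text{if $X,Y\in\g g_\beta$, $X\perp Y$ and $[X,Y]=0$.}
\end{equation}
Let $0\neq E\in\g g_\alpha$ and $n=2\langle\beta,\alpha\rangle/|\alpha|^2$. By the representation theory of $\g{sl}_2$,
\begin{equation}\label{eq:sl2}
\ad E\colon\g g_\beta\to\g g_{\beta+\alpha}\ \text{ is injective if $n\le-1$ and surjective if $n\ge-1$,}
\end{equation}
and $(\ad E)^2\g g_{-\alpha}=\g g_\alpha$.

For $\Phi\subset\Lambda$, let $\g a_\Phi=\bigcap_{\alpha\in\Phi}\ker\alpha$ and $\g a^\Phi=\g a\ominus\g a_\Phi$. Let $\g l_\Phi$ be the centralizer of $\g a_\Phi$, and put $\g n^\Phi=\g n\cap\g l_\Phi$ and $\g n_\Phi=\g n\ominus\g n^\Phi$. Then $\g q_\Phi=\g l_\Phi\oplus\g n_\Phi$ is a parabolic subalgebra. Its nilradical $\g n_\Phi$ is the ideal of $\g n$ generated by the $\g g_\gamma$ with $\gamma\in\Lambda\setminus\Phi$. There is a decomposition into ideals
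\[
\g l_\Phi=\g g^\Phi\oplus\g a_\Phi\oplus\g c_\Phi ,
\]
where $\g g^\Phi$ is generated by the $\g g_{\pm\alpha}$ with $\alpha\in\Phi$, and $\g c_\Phi\subset\g k_0$. The algebra $\g g^\Phi$ is the isometry algebra of the boundary component $B_\Phi=\exp(\g g^\Phi\cap\g p)\cdot o$. Its simple ideals correspond to the connected components of $\Phi$ in the Dynkin diagram. We put $\g l'_\Phi=\g g^\Phi\oplus\g a_\Phi$; this is the subalgebra generated by $\g l_\Phi\cap\g p$. Since $(\ad E)^2\g g_{-\alpha}=\g g_\alpha$, for $\alpha\in\Lambda\setminus\Phi$ we have that
\begin{equation}\label{eq:generate}
\g l'_\Phi,\ \g g_{-\alpha}\text{ and any nonzero $E\in\g g_\alpha$ generate }\g l'_{\Phi\cup\{\alpha\}}.
\end{equation}

If $\Phi=\Lambda\setminus\{\alpha\}$, the coefficient of $\alpha$ defines a gradation $\g n_\Phi=\bigoplus_{k\ge1}\g n^k$ with $\g n^{k+1}=[\g n^1,\g n^k]$.

\begin{lemma}\label{lem:levelone}
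Let $\g g$ be simple, $\Phi=\Lambda\setminus\{\alpha\}$, and let $\g u\neq0$ be an $\g l'_\Phi$-submodule of $\g n^1$. Then $\g u\cap\g g_\alpha$ generates $\g u$, the action of $\g l'_\Phi$ on $\g u$ is faithful, and no simple ideal of $\g g^\Phi$ annihilates a nonzero vector of $\g u$.
\end{lemma}

\begin{proof}
A weight vector of minimal height in $\g u$ is annihilated by $\theta\g n^\Phi$. So it is orthogonal to $[\g n^\Phi,\g n^1]=\g n^1\ominus\g g_\alpha$. Hence every nonzero submodule meets $\g g_\alpha$, and the first claim follows by complete reducibility. The vectors annihilated by an ideal form a submodule. The other claims follow because $\alpha$ is nonzero on $\g a_\Phi$ and adjacent to each component of $\Phi$.
\end{proof}

\subsection{Polar actions}\label{subsec:polar}
Let $H$ be a closed connected subgroup of $G$. Let $\nu\subset\g p$ be the normal space of $H\cdot o$ at $o$, and $C$ the identity component of $H\cap K$. Sections are totally geodesic, and every point lies in a section. For a Lie triple system $\g s\subset\g p$ we put $S=\exp(\g s)\cdot o$ and $\g g_S=\g s\oplus[\g s,\g s]$. We use the following criterion (see~\cite[Section~2]{DDK}): \emph{$H$ acts polarly with section $S$ if and only if $\g s$ is a section of the slice representation of $C$ on $\nu$ and $\g h\perp\g g_S$.} In this case we call $\g h$ a polar subalgebra, and the subspaces $\Ad(k)\g s$, $k\in C$, its linear sections.

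We need three standard properties of polar representations \cite{Da,PT}.
\begin{enumerate}[{\rm (a)}]
\item If $\xi\in\g s$, and $\eta\in\nu$ is orthogonal to $[\g h\cap\g k,\xi]$, then $\Ad(k)\eta\in\g s$ for some $k\in C$ that fixes $\xi$.
\item If $\nu$ is an orthogonal sum of $C$-submodules, then $\g s$ is the sum of its intersections with them, and these are sections of the summands.
\item If $C$ acts nontrivially on $\nu$, then some element of $C$ preserves $\g s$ and acts on it as a hyperplane reflection.
\end{enumerate}
Property (a) and the criterion give our main tool.

\begin{lemma}\label{lem:tool}
Let $\xi,\eta\in\nu$ with $\eta\perp[\g h\cap\g k,\xi]$; this holds if $\xi$ and $\eta$ lie in orthogonal $C$-submodules. Then $\xi$ and $\eta$ lie in a common linear section. In particular, $[\xi,\eta]\perp\g h$ and $[\xi,[\xi,\eta]]\in\nu$.\qed
\end{lemma}

The elements of $G$ that preserve every $H$-orbit form a closed subgroup. Its Lie algebra $\g h^\sat$ is the \emph{saturation} of $\g h$, and $\g h$ is \emph{saturated} if $\g h=\g h^\sat$. Two actions are orbit equivalent precisely when their saturations are conjugate under $I(M)$.

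Let $X^*$ be the Killing field induced by $X\in\g g$, and let $\rho\colon\g g\to\g g_S$ be the $\B$-orthogonal projection. The Cartan involution at any point of $S$ preserves $\g g_S$, and so commutes with $\rho$. Hence, along $S$, the field $\rho(X)^*$ is the component of $X^*$ tangent to $S$. Note that $\g g_S$ acts effectively on $S$.

\begin{lemma}\label{lem:sat}
If $\g h$ is polar, then $\g h^\sat$ is the largest $\g h$-submodule of $\g g$ orthogonal to $\g g_S$. In particular, if $\g h$ is saturated, every subalgebra that contains $\g h$ and is orthogonal to $\g g_S$ equals $\g h$.
\end{lemma}

\begin{proof}
The principal orbits are dense, and their normal spaces are the tangent spaces of the sections $hS$, $h\in H$. So the flow of $X^*$ preserves all orbits if and only if $X^*$ is orthogonal to every $hS$. This means $\rho(\Ad(h)X)=0$ for all $h\in H$.
\end{proof}

A Hermann action is the action of a connected group whose Lie algebra is the fixed point set $\g g^\sigma$ of an automorphism $\sigma$ of order two.

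\begin{theorem}\label{th:known}
Let $M$ be irreducible of rank at least two.
\begin{enumerate}[{\rm (i)}]
\item \cite[Theorem~1.2]{KL} A nontrivial polar action of a connected reductive algebraic subgroup of $G$ is hyperpolar.
\item \cite{Ko02,Ko11} If its cohomogeneity is at least two, it is orbit equivalent to a Hermann action.
\item \cite{BT04} The nonreflective totally geodesic singular orbits of cohomogeneity one actions are, up to congruence, the totally geodesic orbits of the maximal subalgebras
\begin{equation}\label{eq:five}
\g g_2^2\subset\g{so}_{3,4},\quad \g g_2^\C\subset\g{so}_7(\C),\quad \g{sl}_3(\R)\subset\g g_2^2,\quad\g{su}_{1,2}\subset\g g_2^2,\quad\g{sl}_3(\C)\subset\g g_2^\C .
\end{equation}
Each of these subalgebras acts with cohomogeneity one.
\end{enumerate}
\end{theorem}

\subsection{Classes of polar actions}
Let $\emptyset\ne\Psi\subset\Lambda$. A \emph{block} on $\Psi$ is a subalgebra of $\g g^\Psi$ which, up to an automorphism of $\g g^\Psi$, belongs to the following list. In (3) the set $\Psi$ has two components; in the other cases it is connected.
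\begin{enumerate}[{\rm (1)}]
\item The zero subalgebra.
\item For $|\Psi|\ge2$, the fixed point algebra of an automorphism of order two.
\item The graph of an isomorphism between the two simple ideals of $\g g^\Psi$.
\item One of the five subalgebras in \eqref{eq:five}.
\item For $\Psi=\{\alpha_1,\alpha_2\}$ of type $(G_2)$, with $\alpha_1$ short, the subalgebra
\[
\g g_{-\alpha_2}\oplus(\g g_0\cap\g g^\Psi)\oplus\g g_{\alpha_2}\oplus\g g_{2\alpha_1+\alpha_2}\oplus\g g_{3\alpha_1+\alpha_2}\oplus\g g_{3\alpha_1+2\alpha_2}.
\]
\item For $|\Psi|=1$, a nonzero proper reductive algebraic subalgebra that acts polarly on the hyperbolic space $B_\Psi$.
\item For $\Psi=\{\alpha\}$, a subalgebra
\[
\g k'\oplus\g b\oplus(\g g_\alpha\ominus\g v)\oplus\g g_{2\alpha}.
\]
Here $\g b$ is $0$ or $\R H_\alpha$, and $\g v$ is a nonzero subspace of $\g g_\alpha$. Moreover, $\g k'\subset\g k_0\cap\g g^\Psi$ is the Lie algebra of a compact connected group that preserves $\g v$ and acts polarly on it, with a section $\g t$ such that $[\g t,\g t]=0$.
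\end{enumerate}
The two blocks of type (5) act with cohomogeneity one and were found in~\cite{BT13}. The blocks of type (6) are dual to polar actions on compact spaces of rank one and were classified by Kollross~\cite{Ko11,Ko20}. On the Cayley hyperbolic plane, type (7) forces $\dim\g t=1$, so the possible $\g v$ are those of the cohomogeneity one classification~\cite{BB,BT07}.

A \emph{datum} is a triple $D=(\Psi,\g h_\Psi,V)$ of the following kind. The set $\Psi\subset\Lambda$, possibly empty, is the union of mutually orthogonal subsets $\Psi_1,\dots,\Psi_m$. The algebra $\g h_\Psi=\g h_1\oplus\dots\oplus\g h_m$ is a sum of blocks on these subsets. Finally, $V$ is any subspace of $\g a_\Psi$. We call $D$ \emph{reduced} if each $\g h_i$ is saturated for its action on $B_{\Psi_i}$. Let $H_D$ be the connected subgroup of $G$ with Lie algebra
\[
\g h_D=\g h_1\oplus\dots\oplus\g h_m\oplus V\oplus\g n_\Psi .
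\]
In the horospherical decomposition $M\cong B_\Psi\times\g a_\Psi\times\g n_\Psi$, each orbit of $H_D$ is the product of an orbit of $\g h_\Psi$, a translate of $V$, and $\g n_\Psi$.

\begin{theorem}\label{th:main}
Let $M$ be a symmetric space of noncompact type. For every datum $D$, the group $H_D$ is closed and acts polarly on $M$. A section is the product of sections of the blocks and a Euclidean space of dimension $\dim\g a_\Psi-\dim V$.

Conversely, every polar action of a closed connected subgroup of $G$ is orbit equivalent to the action of $H_D$ for some reduced datum $D$.
\end{theorem}

Let $\tilde K_0$ be the compact group of all isometries of $M$ that fix $o$ and normalize $\g a$ and $\g n$. It acts on $\Lambda$ by symmetries of the Dynkin diagram, and it maps reduced data to reduced data.

\begin{theorem}\label{th:congruence}
Two reduced data $(\Psi,\g h_\Psi,V)$ and $(\Psi',\g h'_{\Psi'},V')$ give orbit equivalent actions if and only if there is $k\in\tilde K_0$ such that $k\Psi=\Psi'$, $\Ad(k)V=V'$, and $\Ad(k)\g h_\Psi$ is conjugate to $\g h'_{\Psi'}$ by an inner automorphism of $\g g^{\Psi'}$.
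\end{theorem}

The identity component of $\tilde K_0$ acts trivially on $\g a$, and by inner automorphisms on each $\g g^\Psi$. So only the class of $k$ in the finite group $\pi_0(\tilde K_0)$ matters.

\section{The splitting of a polar action}\label{sec:reduction}

Throughout this section $\g h$ is a saturated polar subalgebra of $\g g$. We do not know in advance that $\g h$ is algebraic, so we first produce a substitute for a Levi decomposition.

\begin{lemma}\label{lem:levi}
After conjugation in $G$, there is $\Phi\subset\Lambda$ such that $\g h=\g r\oplus\g w$, where $\g r\subset\g l_\Phi$ is $\theta$-invariant and $\g w\subset\g n_\Phi$.
\end{lemma}

\begin{proof}
The normalizer $\g y$ of $\g h$ in $\g g$ is algebraic. Write $\g y=\g y_r\oplus\g y_u$, with $\g y_u$ the unipotent radical and $\g y_r$ a reductive Levi factor. By Borel and Tits~\cite{BoT71}, $\g y$ lies in a parabolic subalgebra whose nilradical contains $\g y_u$. By Mostow~\cite{Mo55,Mo56}, $\g y_r$ lies in a Levi factor of this parabolic subalgebra, and some Cartan involution preserves both. So we may assume that $\theta\g y_r=\g y_r\subset\g l_\Phi$ and $\g y_u\subset\g n_\Phi$. Take a section $S$ through $o$.

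Let $X\in\g y$. Then $\Ad(h)X\in X+\g h$, so $\rho(\Ad(h)X)=\rho(X)$ for all $h\in H$. By Lemma~\ref{lem:sat}, the kernel of $\rho|_{\g y}$ is $\g h$. Near a regular point of $S$, the orbits are the fibres of a submersion onto an open subset of $S$. The flow of $X^*$ permutes the orbits, so $X^*$ is projectable, and its projection is $\rho(X)^*$. Therefore $\rho|_{\g y}$ is a homomorphism.

Next we show that $\rho(X)$ is nilpotent for $X\in\g y_u$. Let $|\cdot|_p$ be the norm on $\g g$ defined by the Cartan involution at $p$. An element $X$ is nilpotent if and only if $0$ is in the closure of its adjoint orbit, that is, $\inf_p|X|_p=0$. Given $p$, choose $h\in H$ with $q=hp\in S$. Then
\[
|\rho(X)|_q=|\rho(\Ad(h)X)|_q\le|\Ad(h)X|_q=|X|_p ,
\]
which proves the claim.

Thus $\g i=\rho(\g y_r)\cap\rho(\g y_u)$ is an ideal of the $\theta$-invariant algebra $\rho(\g y_r)$, and it consists of nilpotent elements. For $Z\in\g i$, the element $[Z,\theta Z]\in\g i\cap\g p$ is nilpotent and semisimple, hence zero. So $\ad Z$ is normal and nilpotent, and $Z=0$. It follows that $\g h=\ker\rho|_{\g y_r}\oplus\ker\rho|_{\g y_u}$. The first summand is $\theta$-invariant, because $\rho$ commutes with $\theta$.
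\end{proof}

From now on we take $\Phi$ \emph{maximal} among the subsets of $\Lambda$ with $\g r\subset\g l_\Phi$ and $\g w\subset\g n_\Phi$. Put
\[
\g v=\g n_\Phi\ominus\g w,\qquad \g r_{\g p}=\g r\cap\g p,\qquad \nu_L=(\g l_\Phi\cap\g p)\ominus\g r_{\g p}.
\]
Then $\g v$ is $\g r$-invariant, $\g h\cap\g k=\g r\cap\g k$, and $\nu=\nu_L\oplus\hat{\g v}$ is a sum of $C$-submodules. Let
\[
J=\{\alpha\in\Lambda\setminus\Phi:\g v\cap\g g_\alpha\neq0\},\qquad\Psi=\Phi\cup J.
\]
For $\alpha\in J$, let $\Psi_\alpha$ be the component of $\Phi\cup\{\alpha\}$ that contains $\alpha$.

\begin{proposition}\label{prop:ideal}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item $\g v$ and $\g w$ are $\g l'_\Phi$-invariant. In particular, they are the sums of their intersections with the root spaces.
\item If $X,Y\in\g v$ have different $\g a_\Phi$-weights, then $[X,Y]\in\g v$.
\item $\g w$ is an ideal of $\g n$ and contains $\g n_\Psi$.
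\item For each $\alpha\in J$, the set $\Psi_\alpha$ is a component of $\Psi$, and $\g w\cap\g g^{\Psi_\alpha}\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\xi\in\nu_L$ and $X\in\g v$. By Lemma~\ref{lem:tool}, $[\xi,\hat X]=(1+\theta)[\xi,X]$ is orthogonal to $\g w$, so $[\xi,X]\in\g v$. Thus $\g l_\Phi\cap\g p=\g r_{\g p}\oplus\nu_L$ normalizes $\g v$. Hence $\g l'_\Phi$ normalizes $\g v$ and $\g w$.

(ii) The $\g a_\Phi$-weight spaces of $\g v$ are $\g r$-invariant. If $X,Y\in\g v$ have weights $\chi\neq\chi'$, Lemma~\ref{lem:tool} gives $[\hat X,\hat Y]\perp\g w$. The four terms in \eqref{eq:bracket} have the distinct weights $\pm\chi\pm\chi'$. So each of them is orthogonal to $\g w$:
\begin{equation}\label{eq:weights}
[X,Y]\perp\g w,\qquad[\theta X,Y]\perp\g w.
\end{equation}

(iii) Let $X\in\g v$ and $W\in\g w$ have weights $\chi$ and $\chi''$, and let $Y\in\g v$ have weight $\chi+\chi''$. By \eqref{eq:weights}, $\langle[X,W],Y\rangle=-\langle W,[\theta X,Y]\rangle=0$. So $[\g v,\g w]\subset\g w$. Since $\g w$ is an $\g n^\Phi$-invariant subalgebra, it is an ideal of $\g n$. It contains $\g g_\gamma$ for all $\gamma\in\Lambda\setminus\Psi$, and hence $\g n_\Psi$.

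(iv) Put $\Phi'=\Phi\cup\{\alpha\}$ and $\g v'=\g v\cap\g n_{\Phi'}=\g n_{\Phi'}\ominus(\g w\cap\g n_{\Phi'})$. This subspace is invariant under $\g l'_\Phi$ by (i), under $\g v\cap\g g_\alpha$ by (ii), and under $\g g_{-\alpha}$ by (iii) and adjointness. By \eqref{eq:generate} it is a $\g g^{\Psi_\alpha}$-module. As $\Phi$ is maximal, $\g w\not\subset\g n_{\Phi'}$. So by (i) there is a nonzero $W\in\g w\cap\g g^{\Psi_\alpha}$. Now $[W,\g v']\subset\g v'\cap\g w=0$, and therefore the simple algebra $\g g^{\Psi_\alpha}$ annihilates $\g v'$. Every $\gamma\in J\setminus\{\alpha\}$ is a weight of $\g v'$, and so is orthogonal to $\Psi_\alpha$.
\end{proof}

We now show that $\g h$ is a product.

\begin{proposition}\label{prop:split}
There are a partition of $\Psi$ into mutually orthogonal subsets $\Psi_1,\dots,\Psi_m$, saturated polar subalgebras $\g h_i\subset\g g^{\Psi_i}$, and a subspace $V\subset\g a_\Psi$, such that
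\[
\g h=\g h_1\oplus\dots\oplus\g h_m\oplus V\oplus\g c_\Psi\oplus\g n_\Psi .
\]
For each $i$ one of the following holds:
\begin{enumerate}[{\rm (A)}]
\item $\g h_i$ is a block of type {\rm(3)};
\item $\Psi_i$ is connected and $\g h_i$ is $\theta$-invariant;
\item $\Psi_i=\Psi_\alpha$ for some $\alpha\in J$, and $\g h_i=(\g r\cap\g g^{\Psi_i})\oplus(\g w\cap\g g^{\Psi_i})$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ideal}(iii), $\nu\subset\g l_\Psi$. Let $\tau=(\g l_\Psi\cap\g p)\ominus\nu$; it is the sum of $\g r_{\g p}$ and $(1-\theta)(\g w\cap\g l_\Psi)$. Let $\g f$ be an ideal of $\g g^\Psi$. Then $\nu\cap\g f$ is $C$-invariant. For $\xi\in\nu\cap\g f$ and $\eta\in\nu\ominus(\nu\cap\g f)$, Lemma~\ref{lem:tool} gives $[\xi,[\xi,\eta]]\in\nu\cap\g f$. So $|[\xi,\eta]|^2=\langle[\xi,[\xi,\eta]],\eta\rangle=0$, that is,
\begin{equation}\label{eq:commute}
[\nu\cap\g f,\ \nu\ominus(\nu\cap\g f)]=0 .
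\end{equation}

Let $\g f_t$ run through the simple ideals of $\g g^\Psi$, with projections $\pi_t\colon\g l_\Psi\to\g f_t$. Define $\g d_t$ by the orthogonal decomposition
\begin{equation}\label{eq:three}
\g f_t\cap\g p=(\tau\cap\g f_t)\oplus\g d_t\oplus(\nu\cap\g f_t).
\end{equation}
By linear algebra, $\g d_t=\pi_t(\tau)\ominus(\tau\cap\g f_t)=\pi_t\bigl(\nu\ominus(\nu\cap\g f_t)\bigr)$. So $\g d_t$ commutes with $\nu\cap\g f_t$, by \eqref{eq:commute}. Also $\g d_t\subset\g l_\Phi$, because $\g v$ and $\g w$ are sums of root components. Call $t$ \emph{linked} if $\g d_t\ne0$. If $t$ is not linked, then $\pi_t$ preserves $\nu$, $\tau$ and $\g r_{\g p}$.

If $\g f_t=\g g^{\Psi_\alpha}$ with $\alpha\in J$, then $\g d_t$ commutes with $\g v\cap\g f_t$. Lemma~\ref{lem:levelone}, applied to $\g f_t$, shows that $t$ is not linked.

Let $t$ be linked. Then $\g f_t\subset\g l_\Phi$, and $\g d_t$ is the $\g p$-part of $\pi_t(\g r)\ominus(\g r\cap\g f_t)$. This is an ideal of $\pi_t(\g r)$ that commutes with $\g r\cap\g f_t$. So $\g d_t$ commutes with both other summands in \eqref{eq:three}. Since $\g f_t$ is simple, $\g f_t\cap\g p$ is not the sum of two commuting nonzero subspaces. Hence $\g d_t=\g f_t\cap\g p$, which gives $\pi_t(\g r)=\g f_t$ and $\g r\cap\g f_t=0$. The orthogonal complement $\g r_t$ of $\ker\pi_t$ in $\g r$ is then a $\theta$-invariant ideal isomorphic to $\g f_t$. It is simple and noncompact, so it lies in $\g g^\Psi$.

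Let $T=\{s:\pi_s(\g r_t)\neq0\}$; it has at least two elements. Suppose that some $s\in T$ is not linked. Then $\pi_s(\g r_t)\subset\g r$, so $0\ne[\pi_s(\g r_t),\g r_t]\subset\g r_t\cap\g f_s$. This forces $\g r_t\subset\g f_s$, which is absurd. So every $s\in T$ is linked, and $\g r_s=\g r_t$. In particular, the projection of $\g r$ to $\bigoplus_{s\in T}\g f_s$ is $\g r_t$.

Suppose that $T$ contains three distinct indices $s,t,u$. Take noncommuting $X,Y\in\g r_t\cap\g p$. The pullbacks of $\B$ by $\pi_s,\pi_t,\pi_u$ are positive multiples of the Killing form of $\g r_t$. So for suitable $a,b>0$ the vectors
\[
\xi=\pi_sX-a\,\pi_tX,\qquad\eta=\pi_sY+\pi_tY-b\,\pi_uY
\]
lie in $\nu$. With $\g f=\g f_s\oplus\g f_t$ we have $\xi\in\nu\cap\g f$ and $\eta\perp\nu\cap\g f$, but $[\xi,\eta]\ne0$. This contradicts \eqref{eq:commute}. So $|T|=2$, and $\g r_t$ is a block of type (3).

Let the $\g g^{\Psi_i}$ be the unlinked simple ideals and the sums of the linked pairs. We have shown that $\nu$ is the sum of its intersections with the $\g g^{\Psi_i}$ and with $\g a_\Psi$. By property (b), the same holds for $\g s$, and hence for $\g g_S$. Let $\g h_i$ and $V$ be the projections of $\g h\subset\g q_\Psi$ to $\g g^{\Psi_i}$ and to $\g a_\Psi$. Then $\bigoplus_i\g h_i\oplus V\oplus\g c_\Psi\oplus\g n_\Psi$ is a subalgebra that contains $\g h$ and is orthogonal to $\g g_S$. By Lemma~\ref{lem:sat} it equals $\g h$. In particular, each $\g h_i$ generates a closed subgroup, which by the criterion acts polarly on $B_{\Psi_i}$. It is saturated, again by Lemma~\ref{lem:sat}.
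\end{proof}

\section{The classification in the irreducible case}\label{sec:irreducible}

We now study cases (B) and (C) of Proposition~\ref{prop:split}. We replace $M$ by $B_{\Psi_i}$ and $\g h$ by $\g h_i$. So in the next three propositions $\g g$ is simple and $\g h$ is a saturated polar subalgebra.

\begin{proposition}\label{prop:reductive}
If $\g h\ne\g g$ is $\theta$-invariant, then it is a block of type {\rm(1)}, {\rm(2)}, {\rm(4)} or~{\rm(6)}.
\end{proposition}

\begin{proof}
We first show that $\g h$ is algebraic. Write its center as $\g z\oplus\g a'$, with $\g z\subset\g k$ and $\g a'\subset\g p$. We may assume $\g a'\subset\g a$. As $H$ is closed, $\g z$ generates a compact torus. It remains to see that $\g a'$ equals $\g a''$, the common kernel of the roots that vanish on $\g a'$.

Let $\xi\in\g a''\ominus\g a'$. It centralizes the centralizer of $\g a'$, and hence $\g h$. So $\xi\in\nu$, and $\xi$ is fixed by $C$. Let $\beta$ be a root that does not vanish on $\g a'$, and let $0\neq X\in\g g_\beta$. Then $\hat X\in\nu$, and Lemma~\ref{lem:tool} gives, for all $\xi'\in\g a'$,
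\begin{equation}\label{eq:center}
0=\langle[\hat X,[\hat X,\xi]],\xi'\rangle=2\beta(\xi)\beta(\xi')|X|^2 .
\end{equation}
So all roots vanish on $\xi$, and $\xi=0$. Thus $\g h$ is reductive algebraic.

If $\g h=0$ or $M$ has rank one, we get type (1) or (6). Otherwise we apply Theorem~\ref{th:known}. Suppose the cohomogeneity is at least two. As $\g h$ is saturated, it contains some $\g g^\sigma$. Then $\g m=\g g\ominus\g h$ lies in the $(-1)$-eigenspace of $\sigma$, so $[\g m,\g m]\subset\g h$. Hence $\g h$ is of type (2).

Suppose the cohomogeneity is one. The orbit $H\cdot o$ is totally geodesic. If $\nu$ is a Lie triple system, this orbit is reflective. The reflection in it induces an automorphism $\sigma$ with $\g h\subset\g g^\sigma$ and $\g g^\sigma\perp\nu$, so $\g h=\g g^\sigma$ by Lemma~\ref{lem:sat}. If not, the orbit is singular and nonreflective. Then $\g h\cap\g p$ generates one of the maximal subalgebras in \eqref{eq:five}, and $\g h$ is of type (4).
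\end{proof}

In case (C) we have $\Phi=\Lambda\setminus\{\alpha\}$ and $\g h=\g r\oplus\g w$, with $\g w\ne0$ and $\g v\cap\g g_\alpha\neq0$. Parts (i) to (iii) of Proposition~\ref{prop:ideal} remain valid. We drop the subscript from $\g l_\Phi$ and $\g l'_\Phi$, and put $\g v^k=\g v\cap\g n^k$ and $\g w^k=\g w\cap\g n^k$.

\begin{proposition}\label{prop:higher}
In case {\rm(C)}, if $M$ has rank $r\ge2$, then $\g h$ is a block of type {\rm(5)}.
\end{proposition}

\begin{proof}
We proceed in four steps.

\medskip
\emph{Step 1: $[\g v^1,\g v^1]=\g n^2$ and $\g w^2\ne0$.}
Suppose $\g w^1=0$. Then the first claim is clear. If also $\g w^2=0$, Proposition~\ref{prop:ideal}(ii) gives $\g n^{k+1}=[\g v^1,\g v^k]\subset\g v$ for all $k\ge2$, by induction. This contradicts $\g w\neq0$.

Suppose $\g w^1\neq0$. By Lemma~\ref{lem:levelone} there are nonzero $E\in\g v\cap\g g_\alpha$ and $E'\in\g w\cap\g g_\alpha$. Let $\gamma\in\Phi$ be adjacent to $\alpha$. By \eqref{eq:sl2}, $[E,\g g_\gamma]\subset\g v$ and $[E',\g g_\gamma]\subset\g w$ have dimension $m_\gamma$. So $m_{\alpha+\gamma}\ge2m_\gamma$. If $|\alpha|\ge|\gamma|$, then $\alpha+\gamma$ is Weyl conjugate to $\gamma$, which is impossible. Hence $\alpha$ is shorter than all its neighbours. So $\Sigma$ is of type $(B_r)$, $(BC_r)$ or $(G_2)$, and $\alpha$ is the short simple root. Now $\alpha+\gamma$ is Weyl conjugate to $\alpha$, and $m_\alpha\ge2m_\gamma$.

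By the classification of real simple Lie algebras, $\g g$ is then $\g{so}_{r,r+n}$, $\g{su}_{r,r+n}$ or $\g{sp}_{r,r+n}$, with $n\ge2$. Indeed, these families have $m_\alpha=nm_\gamma$, and the remaining algebras with these root systems have the following multiplicities:
\[
\begin{array}{c|cccccc}
\g g&\g{so}_{2r+1}(\C)&\g{sp}_{2,2}&\g{so}^*_{4r+2}&\g e_6^{-14}&\g g_2^2&\g g_2^\C\\ \hline
(m_\gamma,m_\alpha)&(2,2)&(3,4)&(4,4)&(6,8)&(1,1)&(2,2)
\end{array}
\]
Let $\F=\R$, $\C$ or $\HH$, respectively. Then $\g g^\Phi=\g{sl}_r(\F)$ acts by composition on $\g n^1=\Hom_\F(\F^n,\F^r)$. The space $\g n^2$ consists of the skew-Hermitian $r\times r$ matrices, with $[X,Y]=YX^*-XY^*$, and $\g n^3=0$. The algebra $\g{sl}_r(\F)$ generates all $r\times r$ matrices as a real associative algebra. Hence
\begin{equation}\label{eq:grass}
\g v^1=\Hom_\F(U,\F^r),\qquad\g w^1=\Hom_\F(U^\perp,\F^r)
\end{equation}
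for an $\F$-subspace $0\ne U\subsetneq\F^n$. It follows that $[\g v^1,\g v^1]=[\g w^1,\g w^1]=\g n^2\ne0$.

\medskip
\emph{Step 2: $\g l'\subset\g h$ and $\g v=\g v^1$.}
We claim the following. \emph{Let $\g u\neq0$ be an $\g l'$-submodule of $\g n^2$. If $\xi\in\g l\cap\g p$ satisfies $[X,[X,\xi]]\perp\g u$ for all $X\in\g v^1$, then $\xi\in\g a_\Phi$.}

For $X,Y\in\g v^1$, let $\omega(X,Y)$ be the $\g u$-component of $[X,Y]$. The map $\omega$ is $\g l'$-equivariant, and its values span $\g u$ by Step~1. By polarization, the condition on $\xi$ says that
\begin{equation}\label{eq:omega}
\omega([\xi,X],Y)=\omega(X,[\xi,Y])\qquad\text{for all }X,Y\in\g v^1 .
\end{equation}
The solutions $\xi$ form an $(\g l'\cap\g k)$-module that contains $\g a_\Phi$. If this module is larger, it contains $\g f\cap\g p$ for some simple ideal $\g f$ of $\g g^\Phi$. For $\xi,\xi'\in\g f\cap\g p$ and $T=[\xi,\xi']$, \eqref{eq:omega} gives $\omega([T,X],Y)=-\omega(X,[T,Y])$. By equivariance, $T$ annihilates $\g u$. As $\g f$ is simple, all of $\g f$ annihilates $\g u$. Hence $2\omega([\xi,X],Y)=[\xi,\omega(X,Y)]=0$ for $\xi\in\g f\cap\g p$. But $[\g f\cap\g p,\g v^1]=\g v^1$, since its orthogonal complement in $\g v^1$ is annihilated by $\g f$ and so vanishes by Lemma~\ref{lem:levelone}. Thus $\omega=0$, a contradiction. This proves the claim.

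For $\xi\in\g l\cap\g p$, $X\in\g n^1$ and $Z\in\g n^2$, the gradation shows that
\begin{equation}\label{eq:curv}
\langle[\hat X,[\hat X,\xi]],\hat Z\rangle=2\langle[X,[X,\xi]],Z\rangle=\langle\xi,[\hat X,[\hat X,\hat Z]]\rangle .
\end{equation}
Let $X\in\g v^1$. If $\xi\in\nu_L$ and $Z\in\g w^2$, the left side vanishes by Lemma~\ref{lem:tool}. The claim with $\g u=\g w^2$ gives $\nu_L\subset\g a_\Phi$, and so $\g g^\Phi\subset\g r$. If $\nu_L=\g a_\Phi$, then \eqref{eq:center} holds with $\beta=\alpha$, $0\ne X\in\g v\cap\g g_\alpha$, $\xi\in\g a_\Phi$ and $\xi'\in\g a^\Phi$. This is impossible, as $\alpha$ vanishes on neither space. So $\nu_L=0$ and $\g l'\subset\g h$.

Now for $Z\in\g v^2$ the right side of \eqref{eq:curv} vanishes for all $\xi\in\g l\cap\g p$, by Lemma~\ref{lem:tool}. As $\Phi\ne\emptyset$, the claim forces $\g v^2=0$. Since $\g w$ is an ideal, it contains every $\g n^k$ with $k\ge2$.

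\medskip
\emph{Step 3: $\g s$ is abelian.}
We have $\nu=\hat{\g v}$. Let $X,Y\in\g v$ be such that $\hat X$ and $\hat Y$ lie in a common linear section. Then $[\hat X,\hat Y]$ is orthogonal to $\g l'\oplus\g n^2$, and \eqref{eq:bracket} gives
\begin{equation}\label{eq:common}
[X,Y]=0,\qquad(1+\theta)[\theta X,Y]\in\g c_\Phi\subset\g k_0 .
\end{equation}
If $X$ and $Y$ lie in different root spaces, it follows that $[\theta X,Y]=0$ and $[\hat X,\hat Y]=0$.

Fix $0\neq E\in\g v\cap\g g_\alpha$, and let $\g e=\g v\ominus[\g r\cap\g k,E]$. Since $[\theta\g n^\Phi,E]=0$,
\[
[\g r\cap\g k,E]=[\g r\cap\g k_0,E]\oplus[\g n^\Phi,E].
\]
So $\g e$ is the sum of its root components. For each $Y\in\g e$, the vectors $\hat E$ and $\hat Y$ lie in a common linear section.

We show that $\g e\cap\g g_\alpha=\R E$. Suppose $0\ne Y\in\g e\cap\g g_\alpha$ and $Y\perp E$. Choose $\gamma\in\Phi$ adjacent to $\alpha$ and $0\neq X\in\g g_\gamma$. Then $Y'=[X,Y]\in\g v$ is nonzero by \eqref{eq:sl2}. For $X'\in\g g_\gamma$ we have $[\theta X,X']\in\g a\oplus(\g r\cap\g k_0)$, and therefore
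\[
\langle Y',[X',E]\rangle=-\langle Y,[[\theta X,X'],E]\rangle=0 .
\]
So $Y'\in\g e$. In particular $[\hat E,\hat Y']=0$ and $[E,Y]=0$. Some linear section contains $\hat E$ and $\hat Y+\hat Y'$. By \eqref{eq:jacobi} it also contains
\[
[\hat E,[\hat E,\hat Y+\hat Y']]=2|\alpha|^2|E|^2\hat Y .
\]
Hence it contains both $\hat Y$ and $\hat Y'$, so $[\theta Y,Y']=0$. But $\langle[\theta Y,Y'],X\rangle=|Y'|^2\neq0$, a contradiction.

Consequently $\hat E$ commutes with $\hat{\g e}$, and so with every linear section through $\hat E$. The same then holds for each point of the orbit $\Ad(C)\hat E$. Let $\eta\in\g s$ be orthogonal to $\g s_0=\{\xi\in\g s:[\xi,\g s]=0\}$. Let $\xi$ be a critical point of $\langle\cdot,\eta\rangle$ on $\Ad(C)\hat E$. Then $\xi\perp[\g r\cap\g k,\eta]$. By property (a), an element of $C$ that fixes $\eta$ moves $\xi$ into $\g s$, and hence into $\g s_0$. So all critical values are zero, and $\eta\perp\Ad(C)\hat E$.

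Finally, $\g v\cap\g g_\alpha$ generates $\g v$ as an $\g l'$-module, by Lemma~\ref{lem:levelone}. We have $\g l'=(\g l'\cap\g k)+\g a+\theta\g n^\Phi$, and $\g a+\theta\g n^\Phi$ preserves $\g v\cap\g g_\alpha$. By the Poincar\'e--Birkhoff--Witt theorem, $\g v\cap\g g_\alpha$ generates $\g v$ under $\g l'\cap\g k$. So the orbits $\Ad(C)\hat E$ span $\nu$ as $E$ varies. Thus $\eta=0$ and $\g s=\g s_0$.

\medskip
\emph{Step 4: conclusion.}
Suppose $\g n^3=0$. If $\g w^1=0$, let $\sigma$ be the automorphism equal to $(-1)^k$ in degree $k$ of the gradation of $\g g$. Otherwise let $\sigma$ be the conjugation by the linear map of $\F^{r,r+n}$ that is $-1$ on the subspace $U$ in \eqref{eq:grass} and $+1$ on its orthogonal complement. In both cases $\sigma$ commutes with $\theta$, preserves $\g l$, and equals $-1$ on $\g v$ and $+1$ on $\g w$. The algebra $\g l$ acts faithfully on $\g n^1$, and $\g r$ preserves $\g v$ and $\g w^1$. So $\sigma$ also fixes $\g r$. Hence $\g h\subset\g g^\sigma$, and $\g g^\sigma$ is orthogonal to $\g g_S=\g s$. Lemma~\ref{lem:sat} gives $\g h=\g g^\sigma\supset\theta\g w$, which contradicts $\g h\subset\g q_\Phi$.

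So $\g n^3\ne0$, and by Step~1 we have $\g v=\g n^1$. The coefficient of $\alpha$ in the highest root is at least $3$, so $\Sigma$ is exceptional. Let $\beta\ne\gamma$ be roots of degree one such that $\beta-\gamma$ is not a root. Then $\g g_\gamma\perp[\g l,\g g_\beta]$, so $[\g g_\beta,\g g_\gamma]=0$ by Lemma~\ref{lem:tool} and \eqref{eq:common}. By \eqref{eq:sl2}, $\beta+\gamma$ is not a root either.

For $(E_6)$, $(E_7)$ and $(E_8)$ this contradicts $\g n^2=[\g n^1,\g n^1]\ne0$, because the sum and the difference of two roots are never both roots. For $(F_4)$, number the simple roots along the diagram, with $\alpha_1,\alpha_2$ long. Then $\alpha$ is $\alpha_2$ or $\alpha_3$, and we get a contradiction with
\[
(\beta,\gamma)=(\alpha_2,\ \alpha_1+\alpha_2+2\alpha_3)\qquad\text{or}\qquad(\beta,\gamma)=(\alpha_2+\alpha_3,\ \alpha_3+\alpha_4),
\]
respectively. So $\Sigma$ is of type $(G_2)$ and $\alpha$ is short. The subalgebra $\g l\oplus\g n^2\oplus\g n^3$ contains $\g h$ and is orthogonal to $\g s$. By Lemma~\ref{lem:sat} it equals $\g h$.
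\end{proof}

\begin{proposition}\label{prop:rankone}
In case {\rm(C)}, if $M$ has rank one, then $\g h$ is a block of type {\rm(7)}.
\end{proposition}

\begin{proof}
Here $\Phi=\emptyset$ and $\g r=\g k'\oplus\g b$, with $\g k'\subset\g k_0$ and $\g b\subset\g a$. By property (b),
\[
\g s=(\g a\ominus\g b)\oplus\g s_1\oplus\g s_2 ,
\]
where $\g s_k$ is a section of $\hat{\g v}^k$. Suppose $\g v^2=0$, and write $\g s_1=\hat{\g t}$. Then $[\g s_1,\g s_1]$ is orthogonal to $\g g_{2\alpha}\subset\g h$. So $[\g t,\g t]=0$ by \eqref{eq:bracket}, and $\g h$ is of type (7).

Suppose $\g v^2\neq0$; we derive a contradiction. A nonzero $E'\in\g w^1$ would give $\g g_{2\alpha}=[E',\g g_\alpha]\subset\g w$, by \eqref{eq:sl2}. So $0\ne\g w\subsetneq\g g_{2\alpha}$, and $M$ is a hyperbolic space over $\HH$ or $\OO$. Scale the metric so that the curvature lies in $[-4,-1]$. The space $\g p_2=\g a\oplus\hat{\g g}_{2\alpha}$ is tangent to a quaternionic or Cayley line, of curvature $-4$. A plane spanned by a vector in $\g p_2$ and a vector in $\hat{\g g}_\alpha$ has curvature $-1$.

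If $C$ acted trivially on $\nu$, then $\hat{\g g}_\alpha\subset\g s$, and $\g g_{2\alpha}=[\g g_\alpha,\g g_\alpha]$ would be orthogonal to $\g w$. So, by property (c), $S$ admits a reflection in a totally geodesic hypersurface. Being a hyperbolic space, $S$ must have constant curvature. As $\g s_1$ and $\g s_2$ are nonzero, this curvature is $-1$. Hence $\dim(\g s\cap\g p_2)=1$, which means $\g b=\g a$ and $\dim\g s_2=1$.

Moreover, $[[\g s_1,\g s_1],\g p_2]=0$. In the Cayley case, $\hat{\g g}_\alpha$ is also tangent to a line of curvature $-4$, so $\dim\g s_1=1$. In the quaternionic case, $\g s_1$ is totally real and orthogonal to the quaternionic subspace $\g p_2$. The formula for the curvature tensor then gives $R(\g s_1,\g s_1)\g p_2=0$.

The subspace $\g p'=\g a\oplus\hat{\g w}$ of $\g p_2$ is a $\g k'$-invariant Lie triple system. So $\g h'=\g k'+\g p'+[\g p',\g p']$ is a subalgebra, and it contains $\g h$ and $\theta\g w$. The space $[\g p',\g p']$ is orthogonal to $[\g s_1,\g s_1]$ by the previous paragraph. It is also orthogonal to $[\g s_1,\g s_2]\subset\g g_\alpha\oplus\g g_{-\alpha}$. Thus $\g h'\perp\g g_S$, and Lemma~\ref{lem:sat} gives $\theta\g w\subset\g h$, which is absurd.
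\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We return to an arbitrary $M$. Given a polar action, we pass to its saturation and apply Proposition~\ref{prop:split}. By Propositions~\ref{prop:reductive}, \ref{prop:higher} and~\ref{prop:rankone}, each $\g h_i$ is a saturated block or equals $\g g^{\Psi_i}$. In the latter case we remove $\Psi_i$ from $\Psi$ and add $\g a^{\Psi_i}$ to $V$. This amounts to replacing $\g g^{\Psi_i}$ by $\g a^{\Psi_i}\oplus\g n^{\Psi_i}$, which is still transitive on $B_{\Psi_i}$. Neither this change nor the omission of $\g c_\Psi$ affects the orbits, and we arrive at a reduced datum.

For the first part of the theorem we check that every block is polar. Blocks are algebraic, so they generate closed subgroups. Types (1) and (6) are clear, and types (4) and (5) have cohomogeneity one. For types (2) and (3), we may assume after a conjugation that the block is $\theta$-invariant. The slice representation is then the isotropy representation of a symmetric space. Its sections are the maximal abelian subspaces of $\nu$, so the criterion applies. In type (3) this holds for any scaling of the two factors, since $\nu=\{(X,-aX)\}$ for a constant $a>0$.

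For type (7), the space $\g s=(\R H_\alpha\ominus\g b)\oplus\hat{\g t}$ is a section of the slice representation. By \eqref{eq:jacobi}, $\hat{\g t}$ is a Lie triple system. By \eqref{eq:bracket}, $[\hat{\g t},\hat{\g t}]\subset\g k_0$. So $\R H_\alpha\oplus\g t\oplus\theta\g t\oplus[\hat{\g t},\hat{\g t}]$ is a $\theta$-invariant subalgebra, and $\g s$ is a Lie triple system. Since $[\g k',\g t]\perp\g t$, we have $[\hat{\g t},\hat{\g t}]\perp\g k'$. Also $[H_\alpha,\hat{\g t}]=(1+\theta)\g t$ is orthogonal to the block. Hence the criterion applies again.

Now let $D$ be a datum, and let $\g s_i$ be linear sections of its blocks. The group $H_D$ is closed, by the Langlands decomposition. Its slice representation at $o$ is the product of those of the blocks and the trivial representation on $\g a_\Psi\ominus V$. The Lie triple system $\g s=\bigoplus_i\g s_i\oplus(\g a_\Psi\ominus V)$ is a section of it, and $\g g_S\perp\g h_D$.
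\end{proof}

\section{The congruence problem}\label{sec:congruence}

Let $D=(\Psi,\g h_\Psi,V)$ be a reduced datum. We will recover $D$ from the saturation of $\g h_D$. Put
\[
\Theta=\{\alpha\in\Lambda:H_\alpha\in V\},\qquad\Omega=\Psi\cup\Theta .
\]
Then $\Theta$ is orthogonal to $\Psi$, and $V=\g a^\Theta\oplus(V\cap\g a_\Omega)$.

\begin{lemma}\label{lem:satD}
We have $\g h_D^\sat=\g h_\Psi\oplus\g g^\Theta\oplus(V\cap\g a_\Omega)\oplus\g c_\Omega\oplus\g n_\Omega$.
\end{lemma}

\begin{proof}
The right side is a subalgebra $\g h'$ that contains $\g h_D$ and is orthogonal to $\g g_S$. So $\g h'\subset\g h_D^\sat$. Let $\g m$ be the $\B$-orthogonal complement of $\g h_D^\sat$. It is an $\g h'$-module that contains $\g g_S$. Let $\g m_i$ be the $\B$-orthogonal complement of $\g h_i$ in $\g g^{\Psi_i}$. As $\g h_i$ is saturated, Lemma~\ref{lem:sat} shows that $\g m_i$ is the $\g h_i$-module generated by $\g g_S\cap\g g^{\Psi_i}$. Hence $\g m$ contains
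\[
\g m_L=\g m_1\oplus\dots\oplus\g m_m\oplus(\g a_\Psi\ominus V)\subset\g l_\Omega .
\]
The $\B$-orthogonal complement of $\g h'$ is $\g m_L\oplus\g n_\Omega$. So it suffices to show that $\g n'=\g m\cap\g n_\Omega$ equals $\g n_\Omega$.

We observe that $\g h_i+\g m_i$ generates $\g g^{\Psi_i}$. For a reductive block the sum is already $\g g^{\Psi_i}$. For types (5) and (7), in the notation of Section~\ref{sec:irreducible}, the sum contains $\g l\cap\g p$, $\g w$ and $\hat{\g v}$. So the subalgebra it generates contains $\g l'$, $\g g_\alpha$ and a nonzero vector of $\g g_{-\alpha}$, and we apply the image of \eqref{eq:generate} under $\theta$.

Now $[\g m_L,\g n_\Omega]\subset\g n'$. Thus $\g n'$ is normalized by $\g m_L$ and by $\g h'$, and hence by $\g q_\Omega$. The $\g l_\Omega$-module $\g n_\Omega/\g n'$ is annihilated by $\g m_L$, and so by the ideal that $\g m_L$ generates. This ideal is $\g g^\Psi\oplus(\g a_\Psi\ominus V)$, and it contains $\g a\ominus V$. A root $\gamma\in\Lambda\setminus\Omega$ does not vanish on $\g a\ominus V$, so $\g g_\gamma\subset\g n'$. As $\g n'$ is an ideal of $\g n$, we get $\g n'=\g n_\Omega$.
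\end{proof}

\begin{lemma}\label{lem:least}
Among the parabolic subalgebras $\g q$ of $\g g$ whose nilradical $\g u$ satisfies $\g u\subset\g h_D^\sat\subset\g q$, the algebra $\g q_\Omega$ is the smallest.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:satD}, $\g q_\Omega$ is one of them. Let $\g q$ be another. Then $\g n_\Omega\subset\g q$ and $\g u\subset\g q_\Omega$. So $\g q\cap\g q_\Omega$ is parabolic, with nilradical $\g u+\g n_\Omega$ \cite[Proposition~4.4]{BoT65}. It contains $\g g^\Theta$, and it meets each $\g g^{\Psi_i}$ in a parabolic subalgebra $\g q_i$. The nilradical $\g u_i$ of $\g q_i$ satisfies $\g u_i\subset\g h_i\subset\g q_i$. So $\g u_i$ is an ideal of $\g h_i$ that consists of nilpotent elements, and it lies in the unipotent radical of $\g h_i$.

This radical is zero, except for types (5) and (7). In these types it has smaller dimension than the nilradical of any proper parabolic subalgebra of $\g g^{\Psi_i}$. In type (7) this is because $\g v\ne0$. In type (5) the radical consists of three root spaces and the nilradical of at least five. So $\g q_i=\g g^{\Psi_i}$ for all $i$, and $\g q\supset\g q_\Omega$.
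\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:congruence}]
The condition is sufficient, because the connected group with Lie algebra $\g g^{\Psi'}$ centralizes $V'$ and normalizes $\g n_{\Psi'}$.

Conversely, let an isometry $f$ conjugate $\g h_D^\sat$ to $\g h_{D'}^\sat$. We have $I(M)=G\tilde K_0$. So, after applying an element of $\tilde K_0$ to $D$, we may assume $f\in G$. By Lemma~\ref{lem:least}, $\Ad(f)\g q_\Omega=\g q_{\Omega'}$. Hence $\Omega=\Omega'$, and $f$ lies in the normalizer $Q_\Omega$ of $\g q_\Omega$ in $G$. Every component of $Q_\Omega$ meets $\tilde K_0$, so we may even assume $f\in Q_\Omega^0$.

Then $f$ acts on $\g q_\Omega/\g n_\Omega\cong\g l_\Omega$ by an inner automorphism. It preserves each simple ideal and fixes $\g a_\Omega$ pointwise. By Lemma~\ref{lem:satD}, $\g g^\Theta$ is the sum of the simple ideals of $\g g^\Omega$ that lie in $\g h_D^\sat$. So $\Theta=\Theta'$ and $\Psi=\Psi'$. The same lemma gives $V\cap\g a_\Omega=V'\cap\g a_\Omega$, and hence $V=V'$. It also shows that the inner automorphism induced on $\g g^\Psi$ maps $\g h_\Psi$ to $\g h'_\Psi$.
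\end{proof}

\begin{remark}\label{rem:saturated}
Blocks of types (1) to (5) are always saturated, so being reduced is a condition in rank one only. This is clear for type (1), and the blocks of types (3) and (4) are maximal subalgebras.

For type (2), let $\sigma$ commute with $\theta$. The saturation is $\g g^\sigma\oplus\g e$, for a $\g g^\sigma$-submodule $\g e$ of the $(-1)$-eigenspace of $\sigma$. As $\g e\perp\nu$, we have $\g e\subset\g k$. So $\g e$ commutes with $\g g^\sigma\cap\g p$. By adjointness it also commutes with $\nu$, and hence $\g e=0$.

For type (5), the saturation is graded and has no components in degrees $\pm1$. A nonzero vector of degree $-2$ or $-3$ would produce such a component, by taking brackets with $\g n^3$ or $\g n^2$.
\end{remark}

\section{Hyperpolar actions, foliations and spaces of rank two}\label{sec:special}

The blocks of types (2) to (5) have flat sections and those of type (1) do not. A flat section in a space of rank one is at most a geodesic. So Theorem~\ref{th:main} has the following consequence.

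\begin{corollary}\label{cor:hyperpolar}
The hyperpolar actions on $M$ are, up to orbit equivalence, the actions of the groups $H_D$ for which every block is one of the following:
\begin{enumerate}[{\rm (i)}]
\item a Hermann action, of type {\rm(2)} or {\rm(3)};
\item one of the seven cohomogeneity one actions of types {\rm(4)} and {\rm(5)};
\item a cohomogeneity one action on a hyperbolic space, of type {\rm(6)} or {\rm(7)}.\qed
\end{enumerate}
\end{corollary}

The actions in (iii) are listed in~\cite{BB,BT07,DDR}. The action of $H_D$ has cohomogeneity one in exactly two cases. Either $\Psi=\emptyset$ and $V$ is a hyperplane of $\g a$, or $V=\g a_\Psi$ and there is a single block, of cohomogeneity one. This recovers the classification in~\cite{SS}, and Theorem~\ref{th:congruence} decides which of these actions are equivalent.

\begin{corollary}\label{cor:foliations}
The action of $H_D$ has no singular orbits if and only if each block is zero, or acts without singular orbits on a hyperbolic space.
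\end{corollary}

\begin{proof}
By the description of the orbits, $H_D$ has a singular orbit if and only if some block has one. The blocks of types (3), (4) and (5) have singular orbits. It remains to consider a block $\g g^\sigma$ of type (2), where we may assume that $\g g$ is simple and $\sigma$ commutes with $\theta$.

Suppose it has no singular orbits. Then $\g g^\sigma\cap\g k$ acts trivially on $\nu$, and $\nu=\g s$ is abelian and nonzero. Let $\g g^\pm$ be the eigenspaces of $\sigma\theta$. Then $\nu$ is central in $\g g^+=(\g g^\sigma\cap\g k)\oplus\nu$. Write $\g g^-=\g e\oplus[\nu,\g g^-]$, with $\g e$ the centralizer of $\nu$ in $\g g^-$. We have $[\g e,[\nu,\g g^-]]\subset[\nu,\g g^+]=0$. So $\g e+[\g e,\g e]$ is an ideal of $\g g$ that centralizes $\nu$, and $\g e=0$. Hence $\nu$ is maximal abelian in $\g p$, with centralizer $\g g^+$, and all its root spaces lie in $\g g^-$. Then the bracket of any two root spaces lies in the centralizer of $\nu$. By \eqref{eq:sl2}, this is impossible for an irreducible root system of rank at least two.
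\end{proof}

The polar homogeneous foliations of hyperbolic spaces are listed in~\cite{DL26}, so this determines them on all spaces of noncompact type.

We finish with the spaces studied in~\cite{BD}. Let $M$ be irreducible of rank two. Then a datum has $\Psi=\emptyset$, or it has one block of rank one and $V\in\{0,\g a_\Psi\}$, or it consists of one block of type (1), (2), (4) or (5) on $\Lambda$. For $G_2^\C/G_2$ the result is as follows.

\begin{corollary}\label{cor:G2}
Each polar action on $G_2^\C/G_2$ is orbit equivalent to the action of exactly one of the following subalgebras:
\begin{enumerate}[{\rm (1)}]
\item $V\oplus\g n$, where $V$ is a subspace of $\g a$.
\item $\g h_1\oplus V\oplus\g n_{\{\alpha\}}$, where $\alpha\in\Lambda$ and $V\in\{0,\g a_{\{\alpha\}}\}$. Here $\g h_1\subset\g g^{\{\alpha\}}\cong\g{so}_{1,3}$ is one of
\[
0,\quad\g{so}_2,\quad\g{so}_{1,1},\quad\g{so}_{1,1}\oplus\g{so}_2,\quad\g{so}_3,\quad\g{so}_{1,2},\quad\R E,
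\]
for a fixed nonzero $E\in\g g_\alpha$.
\item The zero subalgebra, the compact real form, the split real form, $\g{sl}_2(\C)\oplus\g{sl}_2(\C)$, $\g{sl}_3(\C)$, or the block of type {\rm(5)}.
\end{enumerate}
\end{corollary}

\begin{proof}
Both boundary components of rank one are real hyperbolic $3$-spaces. Up to inner automorphisms, the blocks in $\g{so}_{1,3}$ are the seven subalgebras in (2) and $\R H_\alpha\oplus\R E$. The first seven are saturated, and the last has the orbits of $\g{so}_{1,2}$. Up to automorphisms, the real Lie algebra $\g g_2^\C$ has three symmetric subalgebras, namely its two real forms and $\g{sl}_2(\C)\oplus\g{sl}_2(\C)$. The Dynkin diagram has no symmetries, so $\tilde K_0$ acts trivially on $\g a$. Now apply Theorems~\ref{th:main} and~\ref{th:congruence} and Remark~\ref{rem:saturated}.
\end{proof}

So, besides the trivial action, the transitive action and the family with $\dim V=1$ in (1), there are exactly $34$ polar actions on $G_2^\C/G_2$. Eight of them have cohomogeneity one, in agreement with \cite[Theorem~4.1]{BD}.

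\end{document}
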